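\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\lex}{lex}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\newcommand{\W}{\mathbb{W}}
\renewcommand{\L}{\mathbb{L}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\aug}{\mathfrak{a}}

\begin{document}

\title{Growth of Lie algebras with a polynomial identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

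\begin{abstract}
Let $L$ be a finitely generated Lie algebra over an arbitrary field. We prove that $L$ has subexponential growth as soon as it satisfies a nontrivial polynomial identity, with an explicit bound that depends only on the number of generators and the degree of the identity. Hence the enveloping algebra of any Lie algebra with an identity is an Ore domain. We also deduce that a finitely generated pro-$p$ group whose completed group algebra grows exponentially contains nonabelian free abstract subgroups. Both results come from a theorem on associative algebras in which decreasing products of bracketed Lyndon words can be rearranged. The proof uses Lyndon words and braided commutators, as V. K. Kharchenko and G.-S. Zhou do for Hopf algebras, with an identity in place of the comultiplication. Its new ingredient is an encoding of Lyndon words that shortens decreasing products by one factor.
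\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A polynomial identity severely restricts the size of a finitely generated associative algebra: by Shirshov's height theorem \cite{Sh}, such an algebra has polynomial growth. For groups there is no restriction of this kind, since free Burnside groups of large odd exponent grow exponentially \cite{Ad}. Lie algebras behave like neither. M. K. Smith showed that subexponential growth passes from a Lie algebra to its enveloping algebra, and obtained in this way algebras of intermediate growth \cite{Sm}. A. I. Lichtman proved that finitely generated solvable Lie algebras have subexponential growth \cite{Li}. V. M. Petrogradsky introduced a scale of growth types, built from iterated logarithms, and located the free solvable and polynilpotent Lie algebras on it \cite{Pe1, Pe3}. Their growth comes closer to exponential as the derived length increases.

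Much less is known for an arbitrary identity. The exponential rate of growth is then smaller than that of the free Lie algebra, by a theorem of Yu. Bahturin and A. Olshanskii on cogrowth \cite{BO}. The nilpotence theorem of E. Zelmanov \cite{Ze2} shows that the Lie algebras of Golod--Shafarevich groups satisfy no identity \cite{WZ, Ze1}. There are also general bounds for codimensions, that is, for the multilinear parts of a relatively free algebra of infinite rank, due to A. N. Grishkov, Yu. P. Razmyslov and Petrogradsky \cite{Gr, Ra, Pe2}. These bounds exceed every exponential function, so they do not control the growth in a fixed number of generators. This leaves the question whether \emph{every} finitely generated Lie algebra with an identity has subexponential growth and, if so, whether it lies on a finite level of Petrogradsky's scale. We know of no earlier answer to either part. In this paper we answer both in the affirmative.

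We write $\gamma_A(n)$ for the dimension of the span of the monomials of length at most $n$ in the generators of an algebra $A$, and $\log_{(j)}$ for the $j$-fold iterate of the logarithm.

\begin{maintheorem}[Theorem \ref{Lie-growth}]\label{main-Lie}
Let $L$ be a Lie algebra over any field, generated by $r$ elements. Assume that $L$ satisfies a nontrivial identity of degree at most $m$, where $m\geq 4$. Put $C=3(4r)^{1/(m-2)}$. Then for all large $n$,
\[
\log\gamma_L(n)\leq \frac{Cn}{(\log_{(m-3)}n)^{1/(m-2)}}
\quad\text{and}\quad
\log\gamma_{U(L)}(n)\leq \frac{Cn}{(\log_{(m-2)}n)^{1/(m-2)}}.
\]
In particular, $L$ and $U(L)$ have subexponential growth.
\end{maintheorem}

Thus the variety of all Lie algebras is the only one that contains a finitely generated algebra of exponential growth. The number of logarithms has to increase with $m$, as the solvable case shows (Remark \ref{sharpness}). Theorem \ref{main-Lie} also implies that $U(L)$ has a classical division ring of fractions whenever $L$ satisfies an identity, whether or not $L$ is finitely generated (Corollary \ref{Ore}).

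Although a law does not limit the word growth of a group, it does limit the growth of its modular group algebra along the powers of the augmentation ideal $\aug$.

\begin{maintheorem}[Theorem \ref{group-growth}]\label{main-group}
Let $p$ be a prime.
\begin{enumerate}
\item If a finitely generated group $G$ satisfies a law, or only a coset identity, then $\dim \F_pG/\aug^{n}$ grows subexponentially.
\item If $G$ is a finitely generated pro-$p$ group and $\dim \F_p[[G]]/\aug^{n}$ does not grow subexponentially, then for each $l\geq 1$ the $l$-tuples that freely generate a free abstract subgroup form a comeagre subset of $G^l$.
\end{enumerate}
\end{maintheorem}

J. S. Wilson and Zelmanov found free abstract subgroups in pro-$p$ groups under a Golod--Shafarevich hypothesis \cite{WZ}. Part (2) needs only exponential growth, and its proof does not use the nilpotence theorem.

Both theorems are derived from a statement about associative algebras. In it, $[u]_\tau$ is the bracketing of a Lyndon word $u$ by the commutator of a diagonal braiding $\tau$, and $<_{\lex}$ is the pseudo-lexicographic order; see Section \ref{section-preliminaries}. The flip gives ordinary commutators, and the signed flip gives supercommutators.

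\begin{maintheorem}[Theorem \ref{braided-growth}]\label{main-braided}
Let $X$ be an alphabet with $r$ letters, $\tau$ an $X$-diagonal braiding, $A=k\langle X\rangle/I$ and $d\geq 3$. Assume that for all Lyndon words $u_1>_{\lex}\cdots>_{\lex}u_d$, the product $[u_1]_\tau\cdots[u_d]_\tau$ is congruent modulo $I$ to a linear combination of the products of the same factors in other orders. Then for all large $n$,
\[
\log\gamma_A(n)\leq \frac{3(4r)^{1/(d-1)}\,n}{(\log_{(d-2)}n)^{1/(d-1)}}.
\]
\end{maintheorem}

We now outline the proof of Theorem \ref{main-braided}. It resembles the construction of PBW bases by Kharchenko \cite{Kh}, in the form given by Zhou \cite{Zh}. There one applies the comultiplication to products of bracketed Lyndon words and reads off which words can be leading words of relations. The irreducible words are then counted through their Lyndon decompositions. We apply an identity to the same products. It shows that every word $u_1\cdots u_d$ with Lyndon factors $u_1>_{\lex}\cdots>_{\lex}u_d$ is a leading word (Proposition \ref{spanning}). We call such a word a \emph{$d$-descent}. Words of this shape also index the Anick resolution in \cite[Appendix A]{Zh}. It remains to count the words that contain no $d$-descent.

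The obstacle to counting is that Lyndon factors may coincide or be prefixes of one another. This cannot happen in a multilinear word, and over a finite alphabet it happens at every scale. We use the shortest Lyndon words below a given Lyndon word $u$ as a new alphabet. (For comparison, in \cite{Zh} the Lyndon words below $u$ generate a subalgebra that governs the comultiplication of $[u]_\tau$.) After its first letter, $u$ is a product of the words obtained from a prefix of $u$ by lowering the last letter. Each such word is recorded by the weight of the unchanged part and by its last letter. These records form an ordered alphabet that does not depend on $u$, and they determine $u$. The main point is that a $(d-1)$-descent among the records extends to a $d$-descent in $u$ (Proposition \ref{encoding}). Induction on $d$ then bounds the generating function by a tower of $d-1$ exponentials.

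Several ingredients are classical. Reduction by decreasing products goes back to Shirshov \cite{Sh}, and its Lie version for multilinear words underlies \cite{Gr, Ra, Pe2}. Lemma \ref{code-letters} (2) is a lemma of Duval \cite{Du}. Cutting a word where it drops below a maximal word is the usual coding of $\beta$-shifts \cite{Pa, Ho}, and recovering a word from references to its own earlier part is the idea of \cite{ZL}. What we add is the effect of this encoding on descents.

Section \ref{section-preliminaries} recalls what we need on growth and on Lyndon words. Sections \ref{section-descents} and \ref{section-counting} reduce to words without long descents and count them, which gives Theorem \ref{main-braided}. Sections \ref{section-Lie} and \ref{section-groups} treat Lie algebras and groups. The proof of Proposition \ref{encoding} is postponed to Section \ref{section-proof}.

\subsection*{Notation and conventions}
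The base field $k$ is arbitrary, and $\mathbb{N}=\{0,1,2,\ldots\}$. The $j$-fold iterates of the exponential and of the natural logarithm are $\exp_{(j)}$ and $\log_{(j)}$, with $\exp_{(0)}(y)=y$. The letter $t$ always denotes a real number with $0<t<1$, and series with nonnegative coefficients take values in $[0,\infty]$. An identity of a Lie algebra is \emph{nontrivial} if it is a nonzero element of a free Lie algebra.

\section{Preliminaries}\label{section-preliminaries}

This section fixes terminology. General references are \cite{KL} for growth and \cite{Kh, Lo, Zh} for Lyndon words.

\subsection{Growth}\hfill

A \emph{weighted set} is a set $Y$ with a map $\wt:Y\to\mathbb{N}$ whose fibres are finite. We put $Y(t):=\sum_{y\in Y}t^{\wt(y)}$. An \emph{alphabet} is a totally ordered weighted set in which all weights are positive. The weight of a word is the sum of the weights of its letters. When we speak of an alphabet with $r$ letters, or of $r$ generators, every letter has weight $1$.

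Let $A$ be an associative algebra or a Lie algebra, generated by a family indexed by an alphabet $X$. Let $A_{\leq n}$ be the span of the monomials of weight at most $n$, and put
\[
\gamma_A(n):=\dim A_{\leq n},\qquad
P_A(t):=\sum_{n\geq 0}\big(\gamma_A(n)-\gamma_A(n-1)\big)t^n=(1-t)\sum_{n\geq 0}\gamma_A(n)t^n,
\]
where $\gamma_A(-1)=0$. If $Y$ is a weighted set and each $A_{\leq n}$ is spanned by a family indexed by the elements of $Y$ of weight at most $n$, then $P_A(t)\leq Y(t)$. A function $\gamma$ grows \emph{subexponentially} if $\limsup_n\gamma(n)^{1/n}\leq 1$. For a finitely generated algebra, this property of $\gamma_A$ does not depend on the generators.

\begin{lemma}\label{multisets}
Let $Y$ be a weighted set with positive weights, and let $M$ be the weighted set of finite multisets of elements of $Y$. Then $\log M(t)\leq Y(t)/(1-t)$.
\end{lemma}

\begin{proof}
We have $M(t)=\prod_{y\in Y}(1-t^{\wt(y)})^{-1}$, and $-\log(1-z)\leq z/(1-z)\leq z/(1-t)$ for $0<z\leq t$.
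\end{proof}

\begin{lemma}\label{series-to-growth}
Let $j,e\geq 1$ be integers and $c>0$. If $P_A(t)\leq \exp_{(j+1)}\big(c(1-t)^{-e}\big)$ for all $t$, then for all large $n$,
\[
\log\gamma_A(n)\leq \frac{3(2c)^{1/e}\,n}{(\log_{(j)}n)^{1/e}}.
\]
\end{lemma}

\begin{proof}
Put $s=\big(c^{-1}\log_{(j)}\sqrt n\big)^{1/e}$ and $t=1-1/s$. For large $n$ we have $s\geq 2$, so $\log(1/t)\leq 2/s$. Since $\gamma_A(n)\leq t^{-n}P_A(t)$ and $\exp_{(j)}(cs^e)=\sqrt n$, we get
\[
\log\gamma_A(n)\leq 2n/s+\sqrt n.
\]
For large $n$ we also have $\log_{(j)}\sqrt n\geq\frac12\log_{(j)}n$ and $\sqrt n\leq n/s$. The bound follows.
\end{proof}

\subsection{Lyndon words}\hfill

Let $X$ be an alphabet and $\langle X\rangle$ the monoid of words on $X$. The length of a word $u$ is $|u|$. If $u=w_1vw_2$, then $v$ is a \emph{factor} of $u$. It is a \emph{prefix} if $w_1$ is empty and a \emph{suffix} if $w_2$ is empty, and it is \emph{proper} if $v\neq u$.

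We write $u\prec v$ if $u=wxu'$ and $v=wyv'$ for some words $w,u',v'$ and letters $x<y$. This relation is transitive, and it totally orders the words of any given length. Moreover,
\begin{equation}\label{compatible}
u\prec v\quad\Longrightarrow\quad w_1uw_2\prec w_1vw_3\qquad\text{for all words } w_1,w_2,w_3.
\end{equation}
We write $u<_{\lex}v$ if $u\prec v$ or if $v$ is a proper prefix of $u$. This is a total order on $\langle X\rangle$, the \emph{pseudo-lexicographic order}.

\begin{definition}
A nonempty word $u$ is \emph{Lyndon} if $s\prec u$ for every nonempty proper suffix $s$ of $u$.
\end{definition}

This is the convention of \cite{Kh, Zh}. It is opposite to that of \cite{Lo}. A Lyndon word $u$ with $|u|\geq 2$ factors as $u=u_Lu_R$, where $u_R$ is its $<_{\lex}$-largest nonempty proper suffix, and both $u_L$ and $u_R$ are Lyndon.

An \emph{$X$-diagonal braiding} $\tau$ is given by nonzero scalars $\tau_{x,y}$, for $x,y\in X$, through $\tau(x\otimes y)=\tau_{x,y}\,y\otimes x$. We extend the scalars to pairs of words, multiplicatively in each argument. The \emph{bracketing} of Lyndon words is defined in the free algebra $k\langle X\rangle$ by $[x]_\tau=x$ for $x\in X$ and
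\[
[u]_\tau=[u_L]_\tau[u_R]_\tau-\tau_{u_L,u_R}[u_R]_\tau[u_L]_\tau .
\]
When all $\tau_{x,y}$ equal $1$ we write $[u]$. This is an element of the free Lie algebra on $X$. Two words have the same \emph{content} if each letter occurs equally often in both.

\begin{proposition}\label{facts}\hfill
\begin{enumerate}
\item[(L1)] If $u>_{\lex}v$ are Lyndon words, then $uv$ is Lyndon.
\item[(L2)] Every word is uniquely a product $u_1\cdots u_l$ of Lyndon words $u_1\leq_{\lex}\cdots\leq_{\lex}u_l$, with $l\geq 0$.
\item[(L3)] For a Lyndon word $u$, the difference $[u]_\tau-u$ is a linear combination of words $v\prec u$ with the same content as $u$.
\end{enumerate}
\end{proposition}

For (L1) and (L2) see \cite[Section 5.1]{Lo}, or \cite[Section 1.3]{Zh} for the present convention. For (L3) see \cite{Kh} or \cite[Section 2]{Zh}. It follows by induction on $|u|$ from \eqref{compatible} and $u_Ru_L\prec u$.

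\section{Descents and leading words}\label{section-descents}

In this section we identify a set of words that can be removed from any algebra as in Theorem \ref{main-braided}. Throughout, $X$ is an alphabet, $\tau$ is an $X$-diagonal braiding and $d\geq 1$.

\begin{definition}
A \emph{$d$-descent} is a word of the form $u_1\cdots u_d$, where $u_1>_{\lex}\cdots>_{\lex}u_d$ are Lyndon words. A word is \emph{$d$-free} if none of its factors is a $d$-descent. We denote by $\W_d(X)$ the weighted set of $d$-free words on $X$, and by $\L_d(X)$ the weighted set of $d$-free Lyndon words.
\end{definition}

\begin{example}\label{small-d}
Letters are Lyndon words, so $\W_1(X)$ consists of the empty word alone. The $2$-free words are the nondecreasing products of letters. If $x>y$ are letters, then $xxyy=x\cdot xy\cdot y$ is a $3$-descent.
\end{example}

\begin{lemma}\label{permutation}
Let $u_1>_{\lex}\cdots>_{\lex}u_d$ be Lyndon words, and let $\sigma\in S_d$ with $\sigma\neq 1$. Then $u_{\sigma(1)}\cdots u_{\sigma(d)}\prec u_1\cdots u_d$.
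\end{lemma}

\begin{proof}
Let $u>_{\lex}v$ be Lyndon words. By (L1), $uv$ is Lyndon, so $v\prec uv$, and hence $vu\prec uv$. Now if $\sigma\neq 1$, then $\sigma(i)>\sigma(i+1)$ for some $i$. By what we have just seen and \eqref{compatible}, exchanging the factors in positions $i$ and $i+1$ strictly increases the product for $\prec$. Finitely many such exchanges lead to $u_1\cdots u_d$.
\end{proof}

\begin{definition}
An ideal $I$ of $k\langle X\rangle$ is \emph{$d$-rearranging} with respect to $\tau$ if, for all Lyndon words $u_1>_{\lex}\cdots>_{\lex}u_d$,
\[
[u_1]_\tau\cdots[u_d]_\tau\ \in\ \sum_{1\neq\sigma\in S_d}k\cdot[u_{\sigma(1)}]_\tau\cdots[u_{\sigma(d)}]_\tau+I .
\]
The coefficients may depend on $u_1,\ldots,u_d$.
\end{definition}

\begin{proposition}\label{spanning}
Let $I$ be a $d$-rearranging ideal. Then every word $w$ is congruent modulo $I$ to a linear combination of $d$-free words with the same content as $w$.
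\end{proposition}

\begin{proof}
The words with a given content form a finite set that is totally ordered by $\prec$, so we may use induction on $w$. Suppose that $w$ is not $d$-free, say $w=w_1u_1\cdots u_dw_2$ with Lyndon words $u_1>_{\lex}\cdots>_{\lex}u_d$. The ideal $I$ contains an element
\[
f=w_1\Big([u_1]_\tau\cdots[u_d]_\tau-\sum_{\sigma\neq 1}\alpha_\sigma[u_{\sigma(1)}]_\tau\cdots[u_{\sigma(d)}]_\tau\Big)w_2,\qquad \alpha_\sigma\in k .
\]
By (L3), Lemma \ref{permutation} and \eqref{compatible}, $w-f$ is a linear combination of words $v\prec w$ with the same content as $w$. The induction hypothesis applies to each of them.
\end{proof}

\section{Words without long descents}\label{section-counting}

In this section we count $d$-free words and prove Theorem \ref{main-braided}. The induction changes the alphabet, which is why we allow infinite alphabets with weights.

\begin{definition}
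The \emph{derived alphabet} of an alphabet $X$ is the set $X':=\mathbb{N}\times X$, with $\wt(j,x)=j+\wt(x)$ and with the order
\[
(j,x)<(j',x')\quad\Longleftrightarrow\quad j<j',\ \text{ or }\ j=j'\text{ and }x<x'.
\]
Note that $X'(t)=X(t)/(1-t)$.
\end{definition}

Everything in the paper rests on the next result.

\begin{proposition}\label{encoding}
For every alphabet $X$ and every $d\geq 2$ there is an injective map
\[
\L_d(X)\longrightarrow X\times\W_{d-1}(X'),\qquad u\longmapsto (x,\widehat u),
\]
such that $\wt(u)=\wt(x)+\wt(\widehat u)$.
\end{proposition}

\begin{proof}
See Section \ref{section-proof}.
\end{proof}

\begin{example}
Let $x>y$ be letters of weight $1$. The construction cuts the Lyndon words $xxyxy$ and $xxyy$ as $x\cdot(xy)(xy)$ and $x\cdot(xy)(y)$. It assigns to them the words $(1,y)(1,y)$ and $(1,y)(0,y)$ on $X'$. The second of these is a $2$-descent, and it corresponds to the $3$-descent of Example \ref{small-d}.
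\end{example}

\begin{proposition}\label{tower}
Let $X$ be an alphabet and $d\geq 1$. For every real number $y>0$ with $y\geq X(t)(1-t)^{-(d-1)}$,
\[
y\cdot\W_d(X)(t)\leq\tfrac12\exp_{(d-1)}(2y).
\]
In particular, $\W_d(X)(t)$ is finite whenever $X(t)$ is finite.
\end{proposition}

\begin{proof}
Put $X_0=X$ and $X_{j+1}=X_j'$, so that $X_j(t)=X(t)(1-t)^{-j}$. For $0\leq j\leq d-1$ let $f_j:=\W_{d-j}(X_j)(t)$. Then $f_{d-1}=1$ by Example \ref{small-d}.

Let $j\leq d-2$. Every factor of a $(d-j)$-free word is $(d-j)$-free. By (L2), a word in $\W_{d-j}(X_j)$ is therefore determined by a multiset of elements of $\L_{d-j}(X_j)$ of the same total weight. Lemma \ref{multisets} and Proposition \ref{encoding} give
\begin{equation}\label{recursion}
\log f_j\ \leq\ \frac{\L_{d-j}(X_j)(t)}{1-t}\ \leq\ \frac{X_j(t)}{1-t}\,f_{j+1}\ \leq\ y\,f_{j+1}.
\end{equation}

We show by induction on $i$ that $yf_{d-1-i}\leq\frac12\exp_{(i)}(2y)$ for $0\leq i\leq d-1$. For $i=0$ this is an equality. Assume it for some $i\leq d-2$ and put $E=\exp_{(i)}(2y)$. Since $E\geq 2y$, we have $y\leq\frac12e^{y}\leq\frac12e^{E/2}$. By \eqref{recursion}, $f_{d-2-i}\leq e^{E/2}$. Hence $yf_{d-2-i}\leq\frac12e^{E}$, which completes the induction. The case $i=d-1$ is the assertion.
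\end{proof}

\begin{theorem}\label{braided-growth}
Let $X$ be an alphabet with $r\geq 1$ letters and $\tau$ an $X$-diagonal braiding. Let $d\geq 3$, let $I$ be an ideal of $k\langle X\rangle$ that is $d$-rearranging with respect to $\tau$, and put $A=k\langle X\rangle/I$. Then for all large $n$,
\[
\log\gamma_A(n)\leq \frac{3(4r)^{1/(d-1)}\,n}{(\log_{(d-2)}n)^{1/(d-1)}}.
\]
\end{theorem}

\begin{proof}
By Proposition \ref{spanning}, $P_A(t)\leq\W_d(X)(t)$. Proposition \ref{tower} applies with $y=r(1-t)^{-(d-1)}\geq 1$ and gives
\[
P_A(t)\leq\exp_{(d-1)}\big(2r(1-t)^{-(d-1)}\big).
\]
Now use Lemma \ref{series-to-growth} with $j=d-2$, $e=d-1$ and $c=2r$.
\end{proof}

\section{Growth of Lie algebras with an identity}\label{section-Lie}

In this section we apply the preceding results to the adjoint representation. The first lemma is standard.

\begin{lemma}\label{multilinear}
Let $L$ be a Lie algebra with a nontrivial identity of degree at most $m$, where $m\geq 2$, and put $d=m-1$. Then there are scalars $\alpha_\sigma$ such that, for all $y_1,\ldots,y_d\in L$,
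\begin{equation}\label{operator-identity}
\ad y_1\cdots\ad y_d=\sum_{1\neq\sigma\in S_d}\alpha_\sigma\,\ad y_{\sigma(1)}\cdots\ad y_{\sigma(d)} .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $L\neq 0$. Over any field, linearization gives a nontrivial multilinear identity of $L$, of some degree $l$ with $2\leq l\leq m$; see \cite[Chapter 4]{Ba}. By the Jacobi identity, it is a linear combination of the monomials $\ad y_{\sigma(1)}\cdots\ad y_{\sigma(l-1)}(y_l)$ with $\sigma\in S_{l-1}$. After renaming variables and rescaling, the coefficient of $\sigma=1$ is $1$. This gives \eqref{operator-identity} with $l-1$ in place of $d$. Multiply it on the left by $m-l$ further operators $\ad y$ in new variables.
\end{proof}

\begin{proposition}\label{Lie-series}
Let $L$ be a Lie algebra generated by a family indexed by an alphabet $X$, and assume that $L$ satisfies \eqref{operator-identity}. Then
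\[
P_L(t)\leq X(t)\cdot\W_d(X)(t)\qquad\text{and}\qquad \log P_{U(L)}(t)\leq\frac{P_L(t)}{1-t}.
\]
\end{proposition}

\begin{proof}
We denote a letter and the corresponding generator by the same symbol. Let $\psi:k\langle X\rangle\to\End_k(L)$ be the algebra map with $\psi(x)=\ad x$ for $x\in X$. For a Lyndon word $u$ the polynomial $[u]$ is a Lie element, so $\psi([u])\in\ad L$. By \eqref{operator-identity}, $\ker\psi$ is $d$-rearranging with respect to the flip.

By the Jacobi identity, $L_{\leq n}$ is spanned by the elements $\psi(w)(x)$ with $w\in\langle X\rangle$, $x\in X$ and $\wt(wx)\leq n$. By Proposition \ref{spanning}, the $d$-free words $w$ suffice. This proves the first inequality.

For the second, choose a totally ordered basis $Y$ of $L$ that contains a basis of every $L_{\leq n}$. Give $y\in Y$ the least weight $n$ such that $y\in L_{\leq n}$. Then $Y(t)=P_L(t)$. Since $[L_{\leq i},L_{\leq j}]\subseteq L_{\leq i+j}$, the usual straightening shows that $U(L)_{\leq n}$ is spanned by the ordered monomials in $Y$ of weight at most $n$. Apply Lemma \ref{multisets}.
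\end{proof}

\begin{theorem}\label{Lie-growth}
Let $L$ be a Lie algebra generated by $r\geq 1$ elements. Assume that $L$ satisfies a nontrivial identity of degree at most $m$, where $m\geq 4$. Put $C=3(4r)^{1/(m-2)}$. Then for all large $n$,
\[
\log\gamma_L(n)\leq \frac{Cn}{(\log_{(m-3)}n)^{1/(m-2)}}
\quad\text{and}\quad
\log\gamma_{U(L)}(n)\leq \frac{Cn}{(\log_{(m-2)}n)^{1/(m-2)}}.
\]
In particular, $L$ and $U(L)$ have subexponential growth.
\end{theorem}

\begin{proof}
Put $d=m-1\geq 3$ and $y=r(1-t)^{-(d-1)}$. Then $X(t)/(1-t)\leq y$. By Lemma \ref{multilinear} and Propositions \ref{Lie-series} and \ref{tower},
\[
P_L(t)\leq\frac{P_L(t)}{1-t}\leq y\cdot\W_d(X)(t)\leq\exp_{(d-1)}(2y),
\qquad
P_{U(L)}(t)\leq\exp_{(d)}(2y).
\]
Apply Lemma \ref{series-to-growth} with $c=2r$ and $e=m-2$, taking $j=m-3$ for $L$ and $j=m-2$ for $U(L)$.
\end{proof}

\begin{corollary}\label{Ore}
Let $L$ be any Lie algebra with a nontrivial identity. Then $U(L)$ has no free subalgebra on two generators, and it is a left and right Ore domain.
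\end{corollary}

\begin{proof}
Any two elements of $U(L)$ lie in $U(L_0)$ for some finitely generated Lie subalgebra $L_0$ of $L$. By Theorem \ref{Lie-growth} they generate an algebra of subexponential growth, which is not free on two generators. The algebra $U(L)$ is a domain by the PBW theorem. A domain over $k$ that fails the left or the right Ore condition contains a free subalgebra on two generators \cite{Ja}.
\end{proof}

For graded Lie algebras, finite generation can be replaced by a growth condition on the generators.

\begin{corollary}\label{graded}
Let $L=\bigoplus_{n\geq 1}L_n$ be a graded Lie algebra with finite-dimensional components and a nontrivial identity. If the Hilbert series of $L/[L,L]$ converges at some $t\in(0,1)$, then so do the Hilbert series of $L$ and of $U(L)$.
\end{corollary}

\begin{proof}
Let $X$ be a set of homogeneous elements that maps bijectively onto a basis of $L/[L,L]$, weighted by degree and totally ordered in any way. Then $X$ generates $L$, and $X(t)$, $P_L(t)$ and $P_{U(L)}(t)$ are the three Hilbert series. Apply Lemma \ref{multilinear} and Propositions \ref{Lie-series} and \ref{tower}.
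\end{proof}

\begin{remark}
The argument has two immediate variants.
\begin{enumerate}
\item Let $A$ be an associative algebra generated by a finitely generated Lie subalgebra $L$. Suppose that a nonzero multilinear associative polynomial vanishes on $L$, so that the pair $(A,L)$ has a weak identity in the sense of \cite{Ra}. Then Theorem \ref{braided-growth} shows that $A$ has subexponential growth.
\item Let $L$ be a Lie superalgebra generated by $r$ homogeneous elements. Suppose that \eqref{operator-identity} holds for all homogeneous $y_i$, with the Koszul signs inserted and with $d\geq 3$. Take $\tau_{x,y}=-1$ if $x$ and $y$ are both odd, and $\tau_{x,y}=1$ otherwise. The proof of Theorem \ref{Lie-growth} then gives the same bounds, with $m=d+1$.
\end{enumerate}
\end{remark}

\begin{remark}\label{sharpness}
For the free solvable Lie algebra of rank $r\geq 2$ and derived length $q\geq 4$, the function $\log\gamma_L(n)$ has the order of $n/(\log_{(q-3)}n)^{1/r}$ \cite{Pe1, Pe3}. So no fixed number of logarithms works for all identities. The defining identity in this example has degree $2^q$. We do not know whether the number $m-3$ in Theorem \ref{Lie-growth} can be lowered to a logarithmic function of $m$.
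\end{remark}

\section{Groups with a law and pro-$p$ groups}\label{section-groups}

In this section we transfer Theorem \ref{Lie-growth} to groups. Fix a prime $p$. For a group $G$, let $\aug$ be the augmentation ideal of $\F_pG$ and put $D_i=\{g\in G\mid g-1\in\aug^i\}$. Group commutators and $p$-th powers make $\bigoplus_{i\geq 1}D_i/D_{i+1}$ a restricted Lie algebra over $\F_p$. By Quillen's theorem \cite{Qu}, its restricted enveloping algebra is the graded algebra $\bigoplus_{i\geq 0}\aug^i/\aug^{i+1}$. Let $L_p(G)$ be the Lie subalgebra generated by $D_1/D_2$. For a pro-$p$ group $G$, the symbol $\aug^n$ in $\F_p[[G]]/\aug^n$ denotes the closure of the $n$-th power of the augmentation ideal of the completed group algebra.

\begin{definition}
A group $G$ satisfies a \emph{coset identity} if there are a nontrivial element $w$ of a free group of finite rank $l$, a subgroup $H$ of finite index in $G$ and elements $a_1,\ldots,a_l\in G$ such that $w(a_1h_1,\ldots,a_lh_l)=1$ for all $h_1,\ldots,h_l\in H$. The case $H=G$ is that of a \emph{law}.
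\end{definition}

We use the following result of Wilson and Zelmanov.

\begin{proposition}[{\cite[Theorem 1]{WZ}}]\label{coset}
If a group $G$ satisfies a coset identity, then $L_p(G)$ satisfies a nontrivial identity.
\end{proposition}

\begin{theorem}\label{group-growth}\hfill
\begin{enumerate}
\item Let $G$ be a finitely generated group that satisfies a coset identity. Then there are $C>0$ and an integer $j\geq 2$ such that, for all large $n$,
\[
\log\dim\F_pG/\aug^n\leq\frac{Cn}{(\log_{(j)}n)^{1/j}}.
\]
\item Let $G$ be a finitely generated pro-$p$ group such that $\dim\F_p[[G]]/\aug^n$ does not grow subexponentially. Then for each $l\geq 1$, the $l$-tuples that freely generate a free abstract subgroup form a comeagre subset of $G^l$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The algebra $\bigoplus_i\aug^i/\aug^{i+1}$ is generated by its component $D_1/D_2$ of degree one, which has finite dimension. So it is a graded quotient of $U(L_p(G))$, and $\dim\F_pG/\aug^n\leq\gamma_{U(L_p(G))}(n)$. Apply Proposition \ref{coset} and Theorem \ref{Lie-growth}, and take $j=m-2$.

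(2) Let $\Gamma$ be a dense finitely generated subgroup of $G$. The finite algebra $\F_p[[G]]/\aug^n$ is spanned by the image of $\Gamma$, so it is a quotient of the corresponding algebra $\F_p\Gamma/\aug^n$. By (1), $\Gamma$ satisfies no coset identity.

Let $w$ be a nontrivial element of the free group of rank $l$, and let $Z_w\subseteq G^l$ be the closed set on which $w$ takes the value $1$. Suppose that $Z_w$ has an interior point. Then $Z_w$ contains $a_1H\times\cdots\times a_lH$ for some open subgroup $H$, and by density we may choose all $a_i$ in $\Gamma$. This is a coset identity of $\Gamma$ with respect to $\Gamma\cap H$, a contradiction. So each $Z_w$ is nowhere dense. There are countably many $w$, and the tuples in question form the complement of $\bigcup_wZ_w$. This complement is therefore comeagre, and it is dense by Baire's theorem.
\end{proof}

\begin{remark}
Golod--Shafarevich pro-$p$ groups satisfy the hypothesis of (2). For them, Zelmanov has proved the stronger conclusion that there is a closed nonabelian free pro-$p$ subgroup \cite{Ze1}. Our argument does not show that exponential growth alone gives a closed subgroup of this kind.
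\end{remark}

\section{Proof of Proposition \ref{encoding}}\label{section-proof}

In this section we construct the map of Proposition \ref{encoding} and check its properties in four lemmas. Throughout, $X$ is an alphabet and $u=x_1\cdots x_n$ is a Lyndon word with letters $x_i\in X$. Put
\[
Q_u:=\{\,x_1\cdots x_i\,a\mid 0\leq i<n,\ a\in X,\ a<x_{i+1}\,\}.
\]
By the definition of $\prec$, a word $v$ satisfies $v\prec u$ if and only if some prefix of $v$ lies in $Q_u$. Define
\[
c_u:Q_u\longrightarrow X',\qquad x_1\cdots x_i\,a\longmapsto\big(\wt(x_1\cdots x_i),\,a\big).
\]

\begin{lemma}\label{code-letters}\hfill
\begin{enumerate}
\item The map $c_u$ is injective and preserves weights. If $q,q'\in Q_u$ and $c_u(q)<c_u(q')$, then $q\prec q'$.
\item Every element of $Q_u$ is a Lyndon word.
\item Every proper suffix of $u$ is uniquely a product of elements of $Q_u$.
\end{enumerate}
\end{lemma}

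\begin{proof}
(1) Weights of letters are positive, so $\wt(x_1\cdots x_i)$ is a strictly increasing function of $i$. Hence $c_u$ is injective, and it clearly preserves weights. Let $q=x_1\cdots x_ia$ and $q'=x_1\cdots x_{i'}a'$ with $c_u(q)<c_u(q')$. If $i=i'$, then $a<a'$ and $q\prec q'$. If $i<i'$, then $q'$ begins with $x_1\cdots x_ix_{i+1}$, and $a<x_{i+1}$ gives $q\prec q'$.

(2) Let $q=x_1\cdots x_ia\in Q_u$. A nonempty proper suffix of $q$ has the form $s=x_{j+1}\cdots x_ia$ with $1\leq j\leq i$. Since $u$ is Lyndon, $x_{j+1}\cdots x_n\prec u$. Compare the prefixes of length $i+1-j$ of these two words. Either $x_{j+1}\cdots x_{i+1}=x_1\cdots x_{i+1-j}$, or $x_{j+1}\cdots x_{i+1}\prec x_1\cdots x_{i+1-j}$. Also $s\prec x_{j+1}\cdots x_{i+1}$, because $a<x_{i+1}$. In both cases $s\prec x_1\cdots x_{i+1-j}$. The last word is a prefix of $q$, as $j\geq 1$. Hence $s\prec q$.

(3) A nonempty proper suffix $s$ of $u$ satisfies $s\prec u$, so $s=qs'$ with $q\in Q_u$. The word $s'$ is a shorter proper suffix of $u$, and existence follows by induction on the length. By (1), no element of $Q_u$ is a prefix of another. This gives uniqueness.
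\end{proof}

By Lemma \ref{code-letters} (3), we may write uniquely
\begin{equation}\label{parsing}
u=x_1\,q_1\cdots q_l,\qquad l\geq 0,\quad q_1,\ldots,q_l\in Q_u .
\end{equation}
We put $\widehat u:=c_u(q_1)\cdots c_u(q_l)\in\langle X'\rangle$. Then $\wt(u)=\wt(x_1)+\wt(\widehat u)$.

\begin{lemma}\label{decoding}
The Lyndon word $u$ is determined by the pair $(x_1,\widehat u)$.
\end{lemma}

\begin{proof}
We recover the prefixes $x_1q_1\cdots q_i$ by induction on $i$. Suppose that $y=x_1q_1\cdots q_{i-1}$ is known, and let $(j,a)$ be the $i$-th letter of $\widehat u$. Then $q_i=za$, where $z$ is the prefix of $u$ of weight $j$. By \eqref{parsing}, $yz$ is also a prefix of $u$. So $z$ is a prefix of $yz$, and by iteration it is a prefix of $y^Nz$ for every $N$. As $y$ is nonempty, $z$ is a prefix of the infinite word $yyy\cdots$. This word has at most one prefix of weight $j$. Hence $z$, and with it $q_i$, is determined by $y$ and $(j,a)$.
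\end{proof}

Regard $c_u(Q_u)$ as a subalphabet of $X'$. Let $\varphi:\langle c_u(Q_u)\rangle\to\langle X\rangle$ be the monoid homomorphism with $\varphi(c_u(q))=q$ for $q\in Q_u$. Thus $u=x_1\varphi(\widehat u)$.

\begin{lemma}\label{substitution}
Let $v,v'\in\langle c_u(Q_u)\rangle$.
\begin{enumerate}
\item If $v\prec v'$, then $\varphi(v)\prec\varphi(v')$. If $v<_{\lex}v'$, then $\varphi(v)<_{\lex}\varphi(v')$.
\item If $v$ is Lyndon, then $\varphi(v)$ is Lyndon and $\varphi(v)\prec u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first statement follows from Lemma \ref{code-letters} (1) and \eqref{compatible}. For the second, note in addition that $\varphi$ takes proper prefixes to proper prefixes.

(2) Write $v=c_u(p_1)\cdots c_u(p_h)$ with $p_i\in Q_u$, so that $\varphi(v)=p_1\cdots p_h$. Since $p_1\in Q_u$, we have $\varphi(v)\prec u$. Since $v$ is Lyndon, (1) gives
\begin{equation}\label{aligned}
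p_i\cdots p_h\prec\varphi(v)\qquad\text{for }2\leq i\leq h.
\end{equation}
Any other nonempty proper suffix of $\varphi(v)$ has the form $s\,p_{i+1}\cdots p_h$, where $1\leq i\leq h$ and $s$ is a nonempty proper suffix of $p_i$. By Lemma \ref{code-letters} (2), $s\prec p_i$, so $s\,p_{i+1}\cdots p_h\prec p_i\cdots p_h$. The last word equals $\varphi(v)$ if $i=1$, and it satisfies \eqref{aligned} otherwise. Hence $\varphi(v)$ is Lyndon.
\end{proof}

The last lemma supplies the extra factor of a descent.

\begin{lemma}\label{extension}
Let $y$ be a nonempty prefix of $u$. Then $y$ has a Lyndon suffix $u_0$ such that $v<_{\lex}u_0$ for every word $v\prec u$.
\end{lemma}

\begin{proof}
Let $u_0$ be the shortest nonempty suffix of $y$ that is a prefix of $u$. It exists, because $y$ itself is such a suffix. Write $u=u_0u'$.

Let $s$ be a nonempty proper suffix of $u_0$. Then $su'$ is a nonempty proper suffix of $u$, so $su'\prec u$. The word $s$ is a suffix of $y$ that is shorter than $u_0$, so it is not a prefix of $u$. Hence $su'$ and $u$ first differ within their first $|s|$ letters. As $|s|<|u_0|$, this gives $s\prec u_0$. So $u_0$ is Lyndon.

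Now let $v\prec u$. If $v$ and $u$ first differ within their first $|u_0|$ letters, then $v\prec u_0$. Otherwise $u_0$ is a proper prefix of $v$. In both cases $v<_{\lex}u_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{encoding}]
By Lemma \ref{decoding}, the map $u\mapsto(x_1,\widehat u)$ is injective on Lyndon words, and we have seen that it preserves weights. It remains to show that $\widehat u$ is $(d-1)$-free if $u$ is $d$-free.

Suppose that $\widehat u=w_1v_1\cdots v_{d-1}w_2$, where $v_1>_{\lex}\cdots>_{\lex}v_{d-1}$ are Lyndon words on $X'$. Put $u_i=\varphi(v_i)$ and $y=x_1\varphi(w_1)$. Then
\[
u=y\,u_1\cdots u_{d-1}\,\varphi(w_2).
\]
By Lemma \ref{substitution}, the words $u_i$ are Lyndon, $u_1>_{\lex}\cdots>_{\lex}u_{d-1}$ and $u_1\prec u$. The word $y$ is a nonempty prefix of $u$. By Lemma \ref{extension}, it has a Lyndon suffix $u_0$ with $u_0>_{\lex}u_1$. So the $d$-descent $u_0u_1\cdots u_{d-1}$ is a factor of $u$, and $u$ is not $d$-free.
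\end{proof}

\end{document}
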